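\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mot}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ttw}{\widetilde{\,t\,}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\renewcommand{\vec}[1]{\mathbf{#1}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[On real M\lowercase{t}V's and their Galois descent]{On the dimension of real multiple $t$ values, \\ and the failure of Galois descent to MZV's}
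\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that in every weight $N\geq300$ some multiple $t$ value is not a rational linear combination of multiple zeta values of weight $N$. More precisely, the real multiple $t$ values of weight $N$ span a $\Q$-vector space of dimension at least $3^{N/3}/(12(N+4)^4)$, which is exponentially larger than the space of MZV's. The same method separates the real cyclotomic MZV's of levels $1,2,4,8$, and those of levels $1,3,9$. On the motivic side, we show that a multiple $t$ value descends to MZV's exactly when the string in front of each argument $1$ gives a multiple of $\zeta^\mot(2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\vec k=(k_1,\ldots,k_d)$ be a tuple of positive integers, of \emph{weight} $\abs{\vec k}=k_1+\cdots+k_d$. We call $\vec k$ \emph{convergent} if it is empty or $k_d\geq2$. Such an index has a \emph{multiple zeta value} (MZV) and, following Hoffman \cite{hoffman19}, a \emph{multiple $t$ value} (MtV):
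\[
\zeta(\vec k)=\sum_{0<n_1<\cdots<n_d}\frac1{n_1^{k_1}\cdots n_d^{k_d}}\,,\qquad
t(\vec k)=\sum_{\substack{0<n_1<\cdots<n_d\\ n_i\text{ odd}}}\frac1{n_1^{k_1}\cdots n_d^{k_d}}\,.
\]
Write $\cZ_N$ and $\cT_N$ for their $\Q$-spans in weight $N$. Placing $\varepsilon_1^{n_1}\cdots\varepsilon_d^{n_d}$ in the numerator of the first series, where $\varepsilon_i^M=1$ and $(k_d,\varepsilon_d)\neq(1,1)$, gives the MZV's of \emph{level} $M$. Their $\Q$-span in weight $N$ is $\cZ^{(M)}_N$. The values of level $2$ are the alternating MZV's, and $\cZ_N\subseteq\cT_N\subseteq\cZ_N^{(2)}$, the first inclusion being due to Murakami \cite{murakami21}.

Zagier's conjecture predicts $\dim\cZ_N=d_N$, where $\sum d_Nx^N=(1-x^2-x^3)^{-1}$. Hoffman's conjecture \cite{hoffman19}, refined to a conjectural basis by Saha \cite{saha17}, predicts that $\dim\cT_N$ is the Fibonacci number $F_N$ for $N\geq2$. These sequences grow like $1.324\ldots^N$ and $1.618\ldots^N$. One therefore expects that an MtV is only exceptionally a combination of MZV's. Such exceptions are Broadhurst's `honorary MZV's' \cite{broadhurst96}, now called Galois descents.

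For motivic values this picture is well established. Brown \cite{brown12} and Deligne \cite{deligne10} determined the motivic spaces of levels $1$ and $2$, and Glanois \cite{glanois16} gave a recursive test for descent. Charlton \cite{charlton21} showed that Saha's elements are motivically independent and that regularised MtV's span all alternating MZV's. He also asked which MtV's descend. Families of descents are given in \cite{murakami21,charlton21,xuzhao23,chs26}.

Identities pass from motivic values to real numbers, but independence statements do not, so none of this work shows that a real MtV fails to be an MZV. Xu and Zhao \cite{xuzhao26} point out that the real descent problem calls for new input from transcendence theory. The lower bounds for the real spaces that we know from the literature are polynomial in the weight. The theorems of Ball--Rivoal \cite{ballrivoal} and Fischler \cite{fischler21} give $\gg\log N$ and $\gg\sqrt{N/\log N}$ independent odd zeta values of weight at most $N$. The Gelfond--Schneider theorem gives $\lfloor N/2\rfloor+1$ independent numbers $\pi^{2a}\log^b(2)$ in $\cZ_N^{(2)}$, which exceeds $d_N$ only for $N\leq8$. \medskip

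Our first result is a lower bound for real MtV's which grows faster than $d_N$.

\begin{Thm}[Theorem \ref{thm:dimT} below]\label{thm:intro:dim}
For every $N\geq2$,
\[
\dim_\Q\cT_N\geq\frac{3^{N/3}}{12(N+4)^4}\,,\qquad\text{where } 3^{1/3}=1.442\ldots\,.
\]
\end{Thm}

This leads to the main result: the ramification at $2$ which distinguishes motivic MtV's from motivic MZV's is also present in the real numbers.

\begin{Thm}[Theorem \ref{thm:main} below]\label{thm:intro:main}
\leavevmode
\begin{itemize}
\item[i)] For every $N\geq300$ there is a convergent index $\vec k$ of weight $N$ with $t(\vec k)\notin\cZ_N$.
\item[ii)] Let $\cY_N$ be spanned by the products $\zeta(\vec k)\log^m(2)$ with $\abs{\vec k}+m\leq1.3N$, together with the MtV's of weight at most $N$ having at most $0.03N$ arguments equal to $1$. Then $\dim(\cT_N\cap\cY_N)/\dim\cT_N$ tends to $0$ exponentially fast.
\end{itemize}
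\end{Thm}

Murakami \cite{murakami21} proved that an MtV with no argument $1$ lies in $\cZ_N$. Part ii) shows that, in order to span $\cT_N$, one has to allow a number of $1$'s proportional to the weight. Since the proof costs no more at higher level, we give it in that generality.

\begin{Thm}[Theorem \ref{thm:dimM} and Corollary \ref{cor:levels} below]
For each $M\geq2$ there is $c_M>0$ with $\dim_\Q\cZ_N^{(M)}\geq c_M(M+1)^{N/3}N^{-3}$ for all $N\geq1$. For all large $N$,
\[
\cZ_N\subsetneq\cZ_N^{(2)}\subsetneq\cZ_N^{(4)}\subsetneq\cZ_N^{(8)}\qquad\text{and}\qquad\cZ_N\subsetneq\cZ_N^{(3)}\subsetneq\cZ_N^{(9)}\,.
\]
\end{Thm}

The proof studies a rectangular matrix of moments $\int_0^1z^{a+b}L_u(z)L_w(z)\,\dd z$ of multiple polylogarithms, in which the words $w$ are about twice as long as the words $u$. In Section \ref{sec:moments} we expand it in a $\Q$-basis $1,\theta_2,\ldots,\theta_D$ of the real values. In Section \ref{sec:zero} we show that, if $D$ is small, the rows of the coefficient of $1$ are independent of the rows of the other coefficients, whatever the real relations may be. This produces a non-zero rational determinant, and in Section \ref{sec:dim} we show that it is too small for its denominator.

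Small determinants of moments are an established route to irrationality; see Zudilin \cite{zudilin17}, Brown \cite{brown26}, Lai \cite{lai26} (who follows Fauzan), and Fischler--Lai--Sprang--Zudilin \cite{flsz26}. The Wronskian argument of Section \ref{sec:zero} is a version of Shidlovsky's lemma \cite{shidlovsky}, which Fischler \cite{fischler16} brought to the study of zeta values. Pad\'e approximation to the whole family of multiple polylogarithms appears in work of Sorokin \cite{sorokin01} and Kawashima \cite{kawashima26}. \medskip

Section \ref{sec:mot} supplies the motivic upper bound needed for Theorem \ref{thm:intro:main} ii). The same computation gives a necessary and sufficient condition in Charlton's descent question.

\begin{Thm}[Theorem \ref{thm:criterion} below]
Let $\vec k$ be convergent. Then $t^\mot(\vec k)$ is a linear combination of motivic MZV's if and only if $t^\mot(k_1,\ldots,k_{i-1})$ is divisible by $\zeta^\mot(2)$ for every $i$ with $k_i=1$. (A prefix which itself ends in $1$ is regularised as in Definition \ref{def:reg}.)
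\end{Thm}

We stress what is not proved. Theorem \ref{thm:intro:dim} falls short of Hoffman's conjecture, since $1.442\ldots<1.618\ldots$. Theorem \ref{thm:intro:main} does not name the index $\vec k$, and it does not exclude expressions by MZV's of arbitrarily large weight.

\section{Moments of multiple polylogarithms}\label{sec:moments}

This section introduces the moments and establishes the two algebraic facts we need about them: a bound for their denominators, and a differential equation for their generating series. Throughout, $M\geq2$ is fixed and $\gamma=M+1$.

\subsection{Polylogarithms of level $M$}
Put
\[
\omega_0=\frac{\dd z}{z}\,,\qquad\omega_j=\frac{z^{j-1}\,\dd z}{1-z^M}\quad(1\leq j\leq M)\,.
\]
These forms have at most simple poles on $\mathbb P^1$. We have $\omega_j=a_j\,\dd z/\Delta$, where
\[
\Delta=z(1-z^M)\,,\qquad a_0=1-z^M\,,\qquad a_j=z^j\quad(1\leq j\leq M)\,.
\]
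Note that $a_0,\ldots,a_M$ is a basis of the rational polynomials of degree at most $M$.

Let $W_m$ consist of the empty word and all words of length at most $m$ in the letters $0,\ldots,M$ whose first letter is not $0$. Then $\#W_m=\gamma^m$, and for $m\geq1$ exactly $M\gamma^{m-1}$ of these words have length $m$. We write $\abs w$ for the length of $w$. For such words define
\[
L_\emptyset=1\,,\qquad L_{wj}(z)=\int_0^zL_w\,\omega_j\,.
\]
If $w=w'j$ we set $w/j=w'$. If $w$ does not end in $j$, any symbol indexed by $w/j$ is zero. Thus
\begin{equation}\label{eqn:dL}
\Delta L_w'=\sum_{j=0}^Ma_jL_{w/j}\,.
\end{equation}

Each $L_w$ is holomorphic for $\abs z<1$, real on $[0,1)$, and vanishes at $0$ unless $w=\emptyset$. Let $R=\min(1,\abs{1-e^{2\pi\mathrm i/M}})$. The only pole of the $\omega_j$ in the disc $\abs{z-1}<R$ is $z=1$. By induction on $\abs w$, we therefore have for $1-R<z<1$
\begin{equation}\label{eqn:at1}
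L_w(z)=\sum_{e=0}^{\abs w}g_{w,e}(z)\log^e(1-z)\,,\qquad g_{w,e}\text{ holomorphic in }\abs{z-1}<R\,.
\end{equation}

\begin{Def}[The space $\cP_K$]
Let $\cP_K\subset\R$ be the $\Q$-span of the following finite list of \emph{generators}: the number $1$, and for $w\in W_{K-1}$ the convergent integrals
\[
\int_0^1L_w\,\omega_0\quad(w\neq\emptyset)\,,\qquad\int_0^1L_w\,(\omega_i-\omega_j)\quad(1\leq i,j\leq M)\,.
\]
\end{Def}

For $j\geq1$ the form $\omega_j$ is a $\Q(\mu_M)$-linear combination of the forms $\dd z/(z-\varepsilon)$ with $\varepsilon\in\mu_M$, and $\omega_i-\omega_j$ has no pole at $1$. The usual iterated integral expression for level $M$ values then gives
\begin{equation}\label{eqn:PinZ}
\cP_K\subseteq\Q(\mu_M)\cdot\big(\cZ_0^{(M)}+\cdots+\cZ_K^{(M)}\big)\,.
\end{equation}

\subsection{Denominators of the moments}
Write $\Lambda_n=\lcm(1,\ldots,n)$.

\begin{Lem}\label{lem:moment}
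For $w\in W_K$ and $a\geq0$, the moment $I(a;w)=\int_0^1z^aL_w\,\dd z$ is a linear combination of the generators of $\cP_K$. The coefficients can be taken in $\Lambda_{a+1}^{-\abs w-1}\Z$, with absolute values summing to at most $\abs w+1$.
\end{Lem}

\begin{proof}
We have $I(a;\emptyset)=1/(a+1)$. For $w=w'j$, integration by parts gives
\[
I(a;w)=\frac1{a+1}\int_0^1L_{w'}\cdot(1-z^{a+1})\,\omega_j\,,
\]
where the boundary terms vanish by $L_w(0)=0$ and \eqref{eqn:at1}. If $j=0$, then $(1-z^{a+1})\omega_0=\omega_0-z^a\dd z$. If $j\geq1$, write $a+j=i-1+cM$ with $1\leq i\leq M$. Then
\[
(1-z^{a+1})\,\omega_j=\omega_j-\omega_i+\sum_{e=0}^{c-1}z^{i-1+eM}\,\dd z\,,
\]
and the exponents in the sum are distinct and at most $a$. In both cases $(a+1)I(a;w)$ is one generator plus at most $a+1$ terms $\pm I(b;w')$ with $b\leq a$. The claim follows by induction on $\abs w$.
\end{proof}

From now until Proposition \ref{prop:dichotomy}, fix integers $p,q\geq1$ and put $K=p+q$. Let $D=\dim_\Q\cP_K$, and fix a basis
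\[
\theta_1=1,\ \theta_2,\ldots,\theta_D
\]
of $\cP_K$. Constants denoted by $C$, and implied constants, may depend on $M$, $p$, $q$ and this basis.

For $u\in W_p$ and $w\in W_q$, the shuffle product writes $L_uL_w$ as a sum of at most $2^K$ functions $L_v$ with $v\in W_K$. So there are unique rational numbers $G_i(a;u,w)$ with
\[
G(a;u,w)\coloneqq\int_0^1z^aL_uL_w\,\dd z=\sum_{i=1}^DG_i(a;u,w)\,\theta_i\,.
\]
Let $c_0$ be a common denominator for the coordinates of the finitely many generators. Lemma \ref{lem:moment} shows that, for all $a\geq0$,
\begin{equation}\label{eqn:height}
c_0\Lambda_{a+1}^{K+1}\,G_i(a;u,w)\in\Z\,,\qquad\abs{G_i(a;u,w)}\leq C\,.
\end{equation}

\subsection{The generating series of the moments}
Define formal series
\[
S^i_{u,w}(x)=\sum_{a\geq0}G_i(a;u,w)\,x^{-a-1}\in\Q[[x^{-1}]]\,.
\]

\begin{Lem}\label{lem:ode}
There are rational numbers $\beta^{i,j}_{u,w}$ such that
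\[
\Delta(x)\frac{\dd}{\dd x}S^i_{u,w}=\sum_{j=0}^Ma_j(x)\big(S^i_{u/j,w}+S^i_{u,w/j}+\beta^{i,j}_{u,w}\big)\,.
\]
Moreover $\beta^{1,j}_{\emptyset,\emptyset}=1$, and $\beta^{i,j}_{\emptyset,\emptyset}=0$ for $i\geq2$.
\end{Lem}

\begin{proof}
For $\abs x>1$ put $S[F](x)=\int_0^1F(z)\,\dd z/(x-z)$, and let $F=L_uL_w$. Since $\Delta F$ vanishes at $0$ and $1$, integration by parts gives
\[
\Delta(x)S[F]'(x)-S[\Delta F'](x)=-\int_0^1F(z)\,\frac{\Delta(x)-\Delta(z)-(x-z)\Delta'(z)}{(x-z)^2}\,\dd z\,.
\]
We also have
\[
a_j(x)S[F](x)-S[a_jF](x)=\int_0^1F(z)\,\frac{a_j(x)-a_j(z)}{x-z}\,\dd z\,.
\]
Both right-hand sides are polynomials in $x$ of degree less than $M$. Their coefficients are integer combinations of moments of $F$, and so lie in $\cP_K$. Together with \eqref{eqn:dL}, this shows that
\[
\Delta\,S[L_uL_w]'-\sum_ja_j\big(S[L_{u/j}L_w]+S[L_uL_{w/j}]\big)
\]
is a combination of $a_0,\ldots,a_M$ with coefficients in $\cP_K$. Expand in powers of $x^{-1}$ and take the coordinate of $\theta_i$ to obtain the equation.

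Finally, $S[1]=\log\big(x/(x-1)\big)$ has rational coefficients, and its differential is $\omega_0+\omega_1+\cdots+\omega_M$. This gives the last assertion.
\end{proof}

\section{Independence of the rational parts}\label{sec:zero}

We have no control over the relations between the real numbers in $\cP_K$, and hence none over the individual coordinates $G_i$. In this section we show that Lemma \ref{lem:ode} alone forces the non-vanishing we need.

\begin{Def}[Moment matrices]
For $n\geq1$, let $\mathbf G$ and $\mathbf G_i$ be the matrices with entries $G(a+b;u,w)$ and $G_i(a+b;u,w)$. The rows are indexed by the pairs $(u,a)$ with $u\in W_p$ of length exactly $p$ and $0\leq a<n$. The columns are indexed by the pairs $(w,b)$ with $w\in W_q$ and $0\leq b<n$.
\end{Def}

Thus $\mathbf G=\sum_i\theta_i\mathbf G_i$, and the number of rows is
\[
r=\nu n\,,\qquad\nu\coloneqq M\gamma^{p-1}\,.
\]

\begin{Prop}\label{prop:zero}
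Suppose that $D<\gamma^{q-p}$ and $n>2M\gamma^{2q}$. If row vectors $y_1,\ldots,y_D\in\Q^r$ satisfy $\sum_iy_i\mathbf G_i=0$, then $y_1=0$.
\end{Prop}

We first record a standard property of unipotent differential systems.

\begin{Lem}\label{lem:constant}
Let $V$ be a $\Q$-vector space with a finite ordered basis. Let $N_0,\ldots,N_M$ be endomorphisms sending each basis vector into the span of the later ones, and put
\[
\nabla=\Delta(x)\frac{\dd}{\dd x}+\sum_ja_j(x)N_j\,.
\]
Then every $\nabla$-stable $\Q(x)$-subspace of $V\otimes\Q(x)$ has the form $U\otimes\Q(x)$, where $U\subseteq V$ is stable under each $N_j$.
\end{Lem}

\begin{proof}
Let the subspace have dimension $h\geq1$. Its top exterior power is a $\nabla$-stable line $\Q(x)\xi$ in $(\bigwedge^hV)\otimes\Q(x)$. The induced action of the $N_j$ on $\bigwedge^hV$ is again strictly triangular for a suitable ordering of the basis. Scale $\xi$ so that its first non-zero coordinate is $1$. That coordinate of $\nabla\xi$ vanishes, and so $\nabla\xi=0$.

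This says $\dd\xi=-\sum_j(N_j\xi)\,\omega_j$. If all coordinates before a given one are constant, then the differential of that coordinate is a constant linear combination of the $\omega_j$. A rational function whose differential has at most simple poles is constant. By induction $\xi$ is constant, so the subspace equals $U\otimes\Q(x)$ with $U=\{v\in V\mid v\wedge\xi=0\}$.

For $v\in U$ we have $\nabla v=\sum_ja_jN_jv\in U\otimes\Q(x)$. The $a_j$ are linearly independent over $\Q$, so each $N_jv$ lies in $U$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}
Write $y_i=(y_{i,u,a})$, and suppose that some $y_{1,u,a}$ is non-zero. \medskip

\paragraph{\bf The differential system:}
Let $A$ be the $\Q$-vector space with basis $e_{i,u}$, for $1\leq i\leq D$ and $u\in W_p$. Let $B$ have basis $e'_w$, for $w\in W_q$. On $V=A\oplus B$ define
\[
N_je_{i,u}=e_{i,u/j}+\sum_{w\in W_q}\beta^{i,j}_{u,w}\,e'_w\,,\qquad N_je'_w=-e'_{wj}\,,
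\]
where $e'_{wj}=0$ if $wj\notin W_q$. List the $e_{i,u}$ by decreasing length of $u$, and then the $e'_w$ by increasing length of $w$. With this order the $N_j$ satisfy the hypothesis of Lemma \ref{lem:constant}. Let $\nabla$ be the associated operator.

Define a $\Q((x^{-1}))$-linear map $\ev\colon V\otimes\Q((x^{-1}))\to B\otimes\Q((x^{-1}))$ by
\[
\ev(e_{i,u})=\sum_wS^i_{u,w}\,e'_w\,,\qquad\ev(e'_w)=e'_w\,.
\]
It commutes with $\nabla$. This is clear on $B$, and on $A$ Lemma \ref{lem:ode} gives
\[
\nabla\ev(e_{i,u})=\sum_w\Big(\Delta\,(S^i_{u,w})'-\sum_ja_jS^i_{u,w/j}\Big)e'_w=\sum_{w,j}a_j\big(S^i_{u/j,w}+\beta^{i,j}_{u,w}\big)e'_w=\ev(\nabla e_{i,u})\,.
\]

Put $s_A=\sum y_{i,u,a}\,x^ae_{i,u}$. For $b\geq0$, the coefficient of $x^{-b-1}e'_w$ in $\ev(s_A)$ is
\[
\sum_{i,u,a}y_{i,u,a}\,G_i(a+b;u,w)\,,
\]
and by hypothesis this vanishes for $b<n$. Let $s_B$ be minus the polynomial part of $\ev(s_A)$, and put $s=s_A+s_B\in V[x]$. Writing $\deg$ for the highest power of $x$ which occurs, we have
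\begin{equation}\label{eqn:pade}
\deg s_A\leq n-1\,,\qquad\deg\ev(s)\leq-n-1\,.
\end{equation}
By Lemma \ref{lem:constant}, the $\Q(x)$-span of $s,\nabla s,\nabla^2s,\ldots$ is $U\otimes\Q(x)$, for a subspace $U\subseteq V$ stable under the $N_j$. In particular $U$ contains every coefficient of the polynomial $s$. \medskip

\paragraph{\bf The space $U$ contains $B$:}
Choose $u=j_1\cdots j_p$ and $a$ with $y_{1,u,a}\neq0$. Apply $N_{j_1}\cdots N_{j_p}$ to the coefficient of $x^a$ in $s$. All words occurring in $s_A$ have length exactly $p$, so the result has $A$-component $\sum_iy_{i,u,a}e_{i,\emptyset}$.

Now apply $N_1$. This gives an element of $U\cap B$. As $N_1B$ does not involve $e'_\emptyset$, its coefficient of $e'_\emptyset$ is
\[
\sum_iy_{i,u,a}\,\beta^{i,1}_{\emptyset,\emptyset}=y_{1,u,a}\neq0\,.
\]
Applying further operators $N_j$ produces, for each $w\in W_q$, an element of $U$ equal to a non-zero multiple of $e'_w$ plus terms indexed by longer words. Hence $B\subseteq U$. So $U=U_A\oplus B$ for some $U_A\subseteq A$, and
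\[
\dim U_A\leq D\gamma^p<\gamma^q=\dim B\,.
\]

\paragraph{\bf The Wronskian:}
Let $h=\dim U$, so that $h<2\gamma^q$. Once some $\nabla^ks$ lies in the $\Q(x)$-span of its predecessors, so do all later ones. Hence $s,\nabla s,\ldots,\nabla^{h-1}s$ is a basis of $U\otimes\Q(x)$. Its determinant $\Omega$, taken in a basis of $U_A$ followed by the basis of $B$, is a non-zero polynomial.

Replacing the $B$-component of each $\nabla^ks$ by $\ev(\nabla^ks)=\nabla^k\ev(s)$ is a unipotent change of coordinates, and leaves $\Omega$ unchanged. The operator $\nabla$ raises degrees by at most $M$, and the $A$-component of $\nabla^ks$ depends only on $s_A$. By \eqref{eqn:pade}, the $k$-th column now has degree at most $n-1+kM$ in the $U_A$-coordinates, and at most $-n-1+kM$ in the $B$-coordinates. Therefore
\[
0\leq\deg\Omega\leq(n-1)\dim U_A-(n+1)\dim B+\tfrac12Mh^2\leq-n+2M\gamma^{2q}<0\,.
\]
This contradiction proves the proposition. \hfill\qedsymbol

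\section{Lower bounds for the real dimensions}\label{sec:dim}

We now compare the arithmetic size of a minor provided by Proposition \ref{prop:zero} with its analytic size.

\subsection{Decay of the singular values}
Put
\[
\kappa=\frac{1-R/2}{1-R/4}\in[\tfrac23,1)\,,\qquad\lambda=-\log\kappa\,.
\]
For $M=2$ we have $R=1$ and $\lambda=\log\frac32$.

\begin{Lem}\label{lem:decay}
The singular values $\sigma_1\geq\cdots\geq\sigma_r\geq0$ of $\mathbf G$ satisfy
\[
\sigma_1\cdots\sigma_r\leq\exp\Big({-}\frac{\lambda r^2}{2(p+2)}+rn\log2+O(n\log n)\Big)\qquad(n\to\infty)\,.
\]
\end{Lem}

\begin{proof}
Let $m\geq0$ and $z_0=1-R/2$. Let $E_m\subset L^2(0,1)$ consist of the functions which are a polynomial of degree less than $m$ on $(0,z_0)$, and which have the form $\sum_{e=0}^pP_e(z)\log^e(1-z)$ with $\deg P_e<m$ on $(z_0,1)$. Then $\dim E_m\leq(p+2)m$.

Consider $z^aL_u$, with $a<n$ and $u\in W_p$. It is bounded by $C$ on the circle $\abs z=1-R/4$. By Cauchy's estimate, its Taylor polynomial at $0$ of degree less than $m$ approximates it on $(0,z_0)$ to within $C\kappa^m$. The functions $z^ag_{u,e}$ from \eqref{eqn:at1} are bounded by $C2^n$ on $\abs{z-1}=3R/4$. So their Taylor polynomials at $1$ approximate them on $(z_0,1)$ to within $C2^n(2/3)^m$. Since $\log^e(1-z)$ is square-integrable, $z^aL_u$ lies within distance $C2^n\kappa^m$ of $E_m$.

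The map $y\mapsto y\mathbf G$ is the composite of
\[
y\mapsto\sum_{u,a}y_{u,a}\,z^aL_u\in L^2(0,1)\qquad\text{and}\qquad F\mapsto\Big(\int_0^1F\,z^bL_w\,\dd z\Big)_{w,b}\,.
\]
The first map differs from its projection onto $E_m$ by an operator of norm at most $C\sqrt n\,2^n\kappa^m$. The second has norm at most $C\sqrt n$. So $\mathbf G$ is within $Cn2^n\kappa^m$, in operator norm, of a matrix of rank at most $(p+2)m$. This gives
\[
\sigma_j\leq Cn\,2^n\kappa^{\lfloor(j-1)/(p+2)\rfloor}\,.
\]
Taking the product over $1\leq j\leq r=\nu n$ proves the lemma.
\end{proof}

\subsection{A small rational determinant}

\begin{Prop}\label{prop:dichotomy}
For $p,q\geq1$ and $K=p+q$,
\[
\dim_\Q\cP_K\geq\min\Big\{\gamma^{q-p}\,,\ \frac{\lambda M\gamma^{p-1}}{2(p+2)(2K+3)}\Big\}\,.
\]
\end{Prop}

\begin{proof}
Assume $D<\gamma^{q-p}$, and let $n$ be large. Among the rows of $\mathbf G_2,\ldots,\mathbf G_D$ choose a basis of their span, and collect these rows in a matrix $\mathbf B$. By Proposition \ref{prop:zero}, the rows of $\mathbf G_1$ and $\mathbf B$ together are linearly independent. There are at most $Dr$ of them. Choose a set of columns giving a non-zero maximal minor, and mark restriction to these columns by a prime. Then
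\[
\delta\coloneqq\det\begin{pmatrix}\mathbf G_1'\\ \mathbf B'\end{pmatrix}=\det\begin{pmatrix}\mathbf G'\\ \mathbf B'\end{pmatrix}\neq0\,,
\]
because each row of $\mathbf G-\mathbf G_1=\sum_{i\geq2}\theta_i\mathbf G_i$ is a real combination of rows of $\mathbf B$.

The first determinant is rational. By \eqref{eqn:height} and the prime number theorem,
\[
\log\abs\delta\geq-Dr\log\big(c_0\Lambda_{2n}^{K+1}\big)=-2D(K+1)\nu n^2+o(n^2)\,.
\]
The second determinant is at most the volume spanned by the rows of $\mathbf G'$, times the product of the lengths of the rows of $\mathbf B'$. That volume is at most $\sigma_1\cdots\sigma_r$, and by \eqref{eqn:height} each of these lengths is $O(\sqrt n)$. So Lemma \ref{lem:decay} gives
\[
\log\abs\delta\leq-\frac{\lambda\nu^2n^2}{2(p+2)}+\nu n^2\log2+o(n^2)\,.
\]
Divide both estimates by $\nu n^2$ and let $n\to\infty$. We obtain
\[
\frac{\lambda\nu}{2(p+2)}\leq2D(K+1)+\log2\leq D(2K+3)\,.\qedhere
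\]
\end{proof}

\begin{Cor}\label{cor:P}
There is $c'_M>0$ with $\dim\cP_K\geq c'_M\gamma^{K/3}K^{-2}$ for all $K\geq3$. For $M=2$ and $K\geq3$,
\[
\dim\cP_K\geq\frac{3^{K/3}}{11(K+6)^2}\,.
\]
\end{Cor}

\begin{proof}
Take $p=\lfloor K/3\rfloor$. Then $q-p\geq K/3$ and $p\geq(K-2)/3$, which gives the first claim. For $M=2$, the second term of the minimum is at least
\[
\frac{\log(3/2)\,3^{(K-5)/3}}{(K/3+2)(2K+3)}\geq\frac{\log(3/2)}{2\cdot3^{2/3}}\cdot\frac{3^{K/3}}{(K+6)^2}\,,
\]
and the constant is $0.097\ldots>\frac1{11}$.
\end{proof}

\subsection{Passage to a single weight}

\begin{Thm}\label{thm:dimM}
For $M\geq2$ there is $c_M>0$ such that $\dim_\Q\cZ_N^{(M)}\geq c_M(M+1)^{N/3}N^{-3}$ for all $N\geq1$.
\end{Thm}

\begin{proof}
Multiplication by the non-zero weight $1$ value $-\log(1-e^{2\pi\mathrm i/M})$ embeds $\cZ_i^{(M)}$ in $\cZ_{i+1}^{(M)}$. By \eqref{eqn:PinZ} we get $\dim\cP_N\leq[\Q(\mu_M):\Q]\,(N+1)\dim\cZ_N^{(M)}$. Now apply Corollary \ref{cor:P}, and adjust the constant to cover $N\leq2$.
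\end{proof}

To reach MtV's we use the following theorem, in the form obtained by applying the period map.

\begin{Thm}[Charlton, {\cite[Theorem 1.3]{charlton21}}]\label{thm:charlton}
The MtV's of weight $N$ with all arguments in $\{1,2\}$, stuffle-regularised by $t(1)=\log(2)$, span $\cZ_N^{(2)}$.
\end{Thm}

\begin{Thm}\label{thm:dimT}
For every $N\geq2$ we have $\dim_\Q\cT_N\geq3^{N/3}/\big(12(N+4)^4\big)$.
\end{Thm}

\begin{proof}
For $N\leq4$ the bound is less than $1$. Let $N\geq5$, and take $M=2$ and $K=N-2$. A stuffle-regularised MtV is a weight-homogeneous polynomial in $\log(2)$ whose coefficients are combinations of convergent MtV's. So \eqref{eqn:PinZ} and Theorem \ref{thm:charlton} give
\[
\cP_K\subseteq\sum_{i+m\leq K}\cT_i\,\log^m(2)\,.
\]
For $i\leq K$, multiplication by $t(N-i)$ embeds $\cT_i$ in $\cT_N$, by the stuffle product. The sum has $N(N-1)/2$ terms, so Corollary \ref{cor:P} yields
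\[
\dim\cT_N\geq\frac2{N^2}\cdot\frac{3^{(N-2)/3}}{11(N+4)^2}\geq\frac{3^{N/3}}{12(N+4)^4}\,.\qedhere
\]
\end{proof}

\section{Galois descent of motivic MtV's}\label{sec:mot}

In this section we determine how the arguments equal to $1$ control the ramification of a motivic MtV.

\subsection{The motivic framework}
Let $\cH^{(1)}\subset\cH^{(2)}$ be the algebras of motivic MZV's and of motivic alternating MZV's. By Deligne \cite{deligne10} there is an isomorphism of graded algebras and comodules
\[
\cH^{(2)}\cong\Q\langle f_1,f_3,f_5,\ldots\rangle\otimes\Q[f_2]\,,\qquad\log^\mot(2)\mapsto f_1\,,\quad\zeta^\mot(2)\mapsto f_2\,,
\]
where the words carry the shuffle product and the deconcatenation coaction. We fix one. For odd $r$, let $\partial_r$ be the derivation which removes an initial letter $f_r$ and kills all other words. It is Brown's operator $D_r$, followed by a linear form on the left tensor factor.

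The algebra $\cH^{(1)}$ is stable under all $\partial_r$ and is killed by $\partial_1$, so its elements do not involve $f_1$. By Brown's theorem \cite{brown12} it has dimension $d_N$ in weight $N$. It is therefore exactly the span of the monomials free of $f_1$.

For an arbitrary index $\vec k$, let $t^\mot(\vec k)$ be the shuffle-regularised motivic MtV of \cite{charlton21}, and put $\ttw^\mot(\vec k)=2^{\abs{\vec k}}t^\mot(\vec k)$. We need only the shape of the derivation formulae.

\begin{Prop}[Charlton, {\cite[Propositions 5.6 and 5.8]{charlton21}}, extending Murakami \cite{murakami21}]\label{prop:dr}
For odd $r\geq3$ there are rational numbers $\psi_r(\vec u)$, zero unless $\abs{\vec u}=r$, and $c_r(\vec m)$, zero unless $\abs{\vec m}-r\geq2$, such that for every index $\vec k$
\[
\partial_r\ttw^\mot(\vec k)=\sum_{\vec k=(\vec u,\vec v)}\psi_r(\vec u)\,\ttw^\mot(\vec v)+\sum_{\vec k=(\vec u,\vec m,\vec v)}c_r(\vec m)\,\ttw^\mot(\vec u,\abs{\vec m}-r,\vec v)\,.
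\]
Moreover
\[
\partial_1\ttw^\mot(k_1,\ldots,k_d)=2\delta_{k_1=1}\ttw^\mot(k_2,\ldots,k_d)-\delta_{k_d=1}\ttw^\mot(k_1,\ldots,k_{d-1})\,.
\]
\end{Prop}

The last term can be removed by changing the regularisation. Let $Y_1,Y_2,\ldots$ be non-commuting variables, and write $Y_{\vec k}=Y_{k_1}\cdots Y_{k_d}$.

\begin{Def}[The regularisation $t^\mot_{\mathrm{reg}}$]\label{def:reg}
Put
\[
\Phi=\sum_{\vec k}2^{\abs{\vec k}}\,t^\mot_{\mathrm{reg}}(\vec k)\,Y_{\vec k}\coloneqq\Big(\sum_{\vec k}\ttw^\mot(\vec k)\,Y_{\vec k}\Big)\exp\big(\log^\mot(2)\,Y_1\big)\,.
\]
For convergent $\vec k$ we have $t^\mot_{\mathrm{reg}}(\vec k)=t^\mot(\vec k)$.
\end{Def}

For odd $r\geq3$, let $\eta_r$ be the $\cH^{(2)}$-linear derivation with $\eta_rY_n=\sum_{\abs{\vec m}=n+r}c_r(\vec m)Y_{\vec m}$, and put $\eta_1=0$. Note that $\eta_rY_1=0$ for all $r$. Define
\[
X_1F=2Y_1F\,,\qquad X_rF=\sum_{\vec u}\psi_r(\vec u)\,Y_{\vec u}F+\eta_rF\quad(r\geq3)\,.
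\]
Proposition \ref{prop:dr} then gives $\partial_r\Phi=X_r\Phi$ for every odd $r$. The $\partial_r$ act on coefficients and commute with the operators $X_{r'}$, so
\begin{equation}\label{eqn:iterate}
\partial_{r_m}\cdots\partial_{r_1}\Phi=X_{r_1}\cdots X_{r_m}\Phi\,.
\end{equation}

\subsection{MtV's with few $1$'s}

\begin{Lem}\label{lem:fewones}
The convergent MtV's of weight $N$ with at most $j$ arguments equal to $1$ span a space of dimension at most $200\cdot8^j\cdot0.74^{-N}$.
\end{Lem}

\begin{proof}
It suffices to bound the motivic span. No $X_r$ lowers the degree in $Y_1$, and $X_1$ raises it by one. By \eqref{eqn:iterate}, the values in question therefore involve only monomials with at most $j$ letters $f_1$. If $x$ marks the weight and $v$ the number of letters $f_1$, the generating series of all monomials is
\[
\frac1{1-x^2}\cdot\Big(1-vx-\frac{x^3}{1-x^2}\Big)^{-1}=\frac1{1-x^2-x^3-vx(1-x^2)}\,.
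\]
At $x=0.74$ and $v=\frac18$ this converges to a value less than $200$. Each monomial being counted contributes at least $8^{-j}\,0.74^N$ to it.
\end{proof}

\subsection{The descent criterion}

\begin{Thm}\label{thm:criterion}
Let $\vec k$ be convergent. Then $t^\mot(\vec k)\in\cH^{(1)}$ if and only if $t^\mot_{\mathrm{reg}}(\vec u)\in\zeta^\mot(2)\cH^{(2)}$ for every decomposition $\vec k=(\vec u,1,\vec v)$.
\end{Thm}

\begin{proof}
An element is free of $f_1$ precisely when it is killed by $\partial_1\partial_{r_m}\cdots\partial_{r_1}$ for all $m\geq0$ and all odd $r_1,\ldots,r_m$. For $S\subseteq\{1,\ldots,m\}$, let $X_S$, $\eta_S$ and $f_S$ be the products, in increasing order of $i\in S$, of the $X_{r_i}$, the $\eta_{r_i}$ and the letters $f_{r_i}$. Write $\langle F,\vec u\rangle$ for the coefficient of $Y_{\vec u}$ in $F$.

Since $\eta_rY_1=0$, we have $X_r(FY_1F')=(X_rF)Y_1F'+FY_1(\eta_rF')$. Applying this repeatedly to $X_1\Phi=2Y_1\Phi$, and using \eqref{eqn:iterate}, gives
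\begin{equation}\label{eqn:split}
\partial_1\partial_{r_m}\cdots\partial_{r_1}\ttw^\mot(\vec k)=2\sum_{\vec k=(\vec u,1,\vec v)}\ \sum_S\langle X_S1,\vec u\rangle\,\langle\eta_{S^c}\Phi,\vec v\rangle\,.
\end{equation}
Taking the weight $0$ part of the coefficients in \eqref{eqn:iterate} shows that $\langle X_S1,\vec u\rangle$ is the coefficient of the word $f_S$ in $2^{\abs{\vec u}}t^\mot_{\mathrm{reg}}(\vec u)$. If every $t^\mot_{\mathrm{reg}}(\vec u)$ is divisible by $f_2$, then \eqref{eqn:split} always vanishes, and so $t^\mot(\vec k)\in\cH^{(1)}$.

Otherwise, take the decomposition with the shortest $\vec u$ for which $t^\mot_{\mathrm{reg}}(\vec u)$ is not divisible by $f_2$. Choose a word $f_{r_1}\cdots f_{r_m}$ of weight $\abs{\vec u}$ occurring in it. In \eqref{eqn:split}, shorter prefixes contribute nothing by minimality. Longer prefixes contribute nothing because their weight exceeds that of every $f_S$. For $\vec u$ itself only $S=\{1,\ldots,m\}$ has the right weight. So \eqref{eqn:split} is a non-zero rational multiple of $t^\mot(\vec v)$. This is non-zero, since $\vec v$ is convergent and $t(\vec v)>0$.
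\end{proof}

\begin{Eg}
If $\vec k$ has no argument $1$, the condition is empty and we recover Murakami's descent. If $k_1=1$, it fails for the empty prefix. By the stuffle product, $t^\mot(2a,\ldots,2a)$ is a rational multiple of a positive power of $\zeta^\mot(2)$. So $t^\mot(2a,\ldots,2a,1,\vec v)$ descends for every non-empty $\vec v$ without $1$'s, as was shown by Xu and Zhao \cite{xuzhao23}. In general, descent never depends on the arguments after the last $1$.
\end{Eg}

\section{Real MtV's which are not MZV's}\label{sec:sep}

It remains to compare the lower bounds of Section \ref{sec:dim} with the following upper bounds. Let $\rho=1.324717\ldots$ be the real root of $x^3=x+1$.

\begin{Thm}[Terasoma \cite{terasoma02}, Deligne--Goncharov \cite{delignegoncharov}]\label{thm:upper}
For all $N\geq0$ we have $\dim\cZ_N\leq d_N\leq\rho^N$ and $\dim\cZ_N^{(2)}\leq F_{N+1}$. Both $\dim\cZ_N^{(3)}$ and $\dim\cZ_N^{(4)}$ are at most $2^N$.
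\end{Thm}

\begin{Thm}\label{thm:main}
For every $N\geq300$ we have $\cT_N\not\subseteq\cZ_N$. With $\cY_N$ as in Theorem \ref{thm:intro:main}, the ratio $\dim\cY_N/\dim\cT_N$ tends to $0$ exponentially fast.
\end{Thm}

\begin{proof}
We have $\frac13\log3>0.3662$ and $\log\rho<0.2812$. By Theorems \ref{thm:dimT} and \ref{thm:upper},
\[
\log\frac{\dim\cT_N}{\dim\cZ_N}\geq0.085N-\log12-4\log(N+4)\,.
\]
At $N=300$ the right-hand side exceeds $25.5-25.36>0$, and it increases from there on. This proves the first claim.

For the second, Theorem \ref{thm:upper} and Lemma \ref{lem:fewones} give
\[
\dim\cY_N\leq(1.3N+1)^2\rho^{1.3N}+200(N+1)\,8^{0.03N}\,0.74^{-N}\,.
\]
Here $1.3\log\rho<0.3656$ and $0.03\log8-\log0.74<0.3636$. Both exponents are smaller than $\frac13\log3$, so Theorem \ref{thm:dimT} completes the proof.
\end{proof}

\begin{Cor}\label{cor:levels}
For all large $N$, the inclusions $\cZ_N\subset\cZ_N^{(2)}\subset\cZ_N^{(4)}\subset\cZ_N^{(8)}$ and $\cZ_N\subset\cZ_N^{(3)}\subset\cZ_N^{(9)}$ are strict.
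\end{Cor}

\begin{proof}
Combine Theorems \ref{thm:dimM} and \ref{thm:upper} with the inequalities
\[
4^{1/3}>3^{1/3}>\rho\,,\qquad5^{1/3}>\tfrac{1+\sqrt5}2\,,\qquad10^{1/3}>9^{1/3}>2\,.\qedhere
\]
\end{proof}

\begin{Rem}
The unequal lengths of $u$ and $w$ are essential. Up to polynomial factors, the analytic estimate needs $\gamma^p>D$, and Proposition \ref{prop:zero} needs $\gamma^q>D\gamma^p$. Together they require $\gamma^{p+q}>D^3$, which is the source of the cube root. A fourth root would not have been enough for Theorem \ref{thm:main}, since $3^{1/4}=1.316\ldots<\rho$. Reaching the growth rate in Hoffman's conjecture will need a further idea.
\end{Rem}

\end{document}
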